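\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.4cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{mainresult}{Main Result}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Orthogonal ensembles with arbitrary weights:\\
Toda averages and a zero--one law for the thermodynamic limit}
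\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a universality theorem for the orthogonal ensemble that makes no
assumption on the weight. For every measure and every matrix size, at all
positions and scales outside a Carleson set with a universal bound, the
spectrum either fluctuates like that of the Gaussian Orthogonal Ensemble or is
frozen. The corresponding statement for the unitary ensemble is false. The
proof starts from an exact formula, valid for even and odd sizes, which writes a
product of two partition functions as an average of explicit Toda
$\tau$-functions. It follows that in every thermodynamic limit the real line
splits into a reflectionless part and a frozen part, both deterministic. When
the spectrum lies near finitely many intervals, the theta function law known
for analytic potentials holds if and only if almost no point of these intervals
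is frozen. A local condition on the weight rules out freezing.
\end{abstract}

\tableofcontents

\section{Introduction}

Much of the usefulness of random matrices in mathematics and physics rests on
universality. The fluctuations of the spectrum are expected to depend on the
symmetry of the ensemble, and hardly at all on the weight that defines it. An
early instance is the formula of Dyson and Mehta~\cite{DM} for the variance of
a linear statistic. Rigorous versions of this principle require a regular
weight, and some restriction appears unavoidable, since a weight can pin the
eigenvalues in place. We show that, for the mesoscopic fluctuations of real
symmetric matrices, pinning is essentially the only thing that can go wrong.

Let $\mu$ be a positive Borel measure on $\R$, let $\Delta$ denote the
Vandermonde determinant, and set
\begin{equation}\label{tau}
\tau_n=\tau_n(\mu)=\frac1{n!}\int_{\R^n}|\Delta(\lambda)|\prod_{i=1}^n d\mu(\lambda_i).
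\end{equation}
We assume only that $0<\tau_n<\infty$. The \emph{orthogonal ensemble} with
weight $\mu$ is the orthogonally invariant random symmetric matrix $M$ of order
$n$ whose eigenvalues have joint law proportional to the integrand
in~\eqref{tau}. The choice $d\mu=\exp(-x^2/2+\sum_j t_jx^j)\,dx$ gives the
matrix model with couplings $t_j$, and $t_j=0$ gives the Gaussian Orthogonal
Ensemble (GOE). Here $\mu$ may also be singular or atomic, and may depend on
$n$ in any way.

As functions of the couplings, the $\tau_{2n}$ are $\tau$-functions of the Pfaff
lattice~\cite{AHvM,AvM}, and the full sequence solves the large BKP
hierarchy~\cite{vdL}. Benassi, Dell'Atti and Moro~\cite{BDM} use the Pfaff
lattice to study the thermodynamic limit. They interpret the entries $w^k_n$ of
the Lax matrix as order parameters, compute them for the GOE, and derive an
integrable hydrodynamic chain by a formal expansion. They leave open the
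evaluation of observables for arbitrarily many couplings, the treatment of odd
sizes, and the analysis of the singularities that signal phase transitions.
Behind these problems lies one question: which thermodynamic limits can the
orthogonal ensemble have?

For the unitary ensemble such questions can be approached for general weights,
because the Lax matrix is a Jacobi matrix; see Remling~\cite{Rem} and Breuer and
Duits~\cite{BD}. The Pfaff Lax matrix has infinitely many diagonals, and the
known limit theorems for the orthogonal ensemble use the smoothness of the
potential instead. Johansson~\cite{Joh} treated the one-cut case.
Shcherbina~\cite{Shc} and Borot and Guionnet~\cite{BG} treated analytic
off-critical potentials with several cuts. Bekerman, Lebl\'e and
Serfaty~\cite{BLS} allowed finite smoothness and critical points, with
constraints on the test function. Mesoscopic theorems for sufficiently smooth
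potentials are proved in~\cite{BL,Pei}, and rough test functions for the
Gaussian weight are considered in~\cite{Zha}. We know of no earlier description
of the fluctuations for an arbitrary weight.

Our approach uses a single order parameter. Let $\tilde M$ be an independent
copy of $M$, and put
\begin{equation}\label{xi}
\sigma(x)=\sgn\det(x-M),\qquad \tilde\sigma(x)=\sgn\det(x-\tilde M),\qquad
\xi=\frac{1-\sigma\tilde\sigma}{2}.
\end{equation}
For $z=x+iy$ with $y>0$, let $d\omega_z(t)=y\,dt/(\pi|t-z|^2)$ be the harmonic
measure, and write $\xi(z)=\int\xi\,d\omega_z$. We measure the fluctuations at
position $x$ and scale $y$ by
\begin{equation}\label{kappa}
\kappa(z)=2y^2\,\Var\Tr(z-M)^{-1},
\end{equation}
where $\Var Z=\E|Z-\E Z|^2$. With this normalisation, the mesoscopic value of
$\kappa$ in the bulk of the GOE is $1$. Our results are as follows.

\begin{mainresult}[Pfaff and Toda $\tau$-functions]\label{res1}
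For every weight and every $n$, the product
$\tau_{n+j}(e^f\mu)\,\tau_{n-j}(e^{-f}\mu)/\tau_n^2$ is an average of Toda
$\tau$-functions determined by $\xi$. In particular,
\[
\kappa(z)=\E\sin^2\pi\xi(z)\in[0,1],\qquad
\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2}=\frac14\int_\R\big(1-(\E\sigma(x))^2\big)\,dx .
\]
\end{mainresult}

This combines Theorems~\ref{thm:super} and~\ref{thm:explicit} with
Corollary~\ref{cor:trace}. The superposition of two orthogonal ensembles goes
back to Dyson~\cite{Dys} and Gunson~\cite{Gun}. Forrester and Rains~\cite{FR}
found the special weights for which its alternate points form a unitary
ensemble. We condition on the superposition instead, and the weight then drops
out. This link with the Toda lattice is different from those
of~\cite{AvM,Zab}.

\begin{mainresult}[Zero--one law]\label{res2}
There is an absolute constant $C$ such that, for every weight, every $n$ and
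every bounded interval $I$,
\begin{equation}\label{main}
\int_I\int_0^{|I|}\Big(\kappa(x+iy)\big(1-\kappa(x+iy)\big)\Big)^{12}\,
\frac{dy}{y}\,dx\le C|I| .
\end{equation}
Where $\kappa$ is close to $1$, the linear statistics at that position and scale
are close to Gaussian, with the Dyson--Mehta variance of the GOE. Where $\kappa$
is close to $0$, they are close to deterministic.
\end{mainresult}

This is Theorem~\ref{thm:01} together with Proposition~\ref{prop:phases}. For
small $\varepsilon$, an average point $x$ therefore has
$\varepsilon<\kappa<1-\varepsilon$ on a set of scales of logarithmic length
$O(\varepsilon^{-12})$, however large $n$ is and however the weight is chosen.
No such bound holds for the unitary ensemble (Remark~\ref{rem:sharp}). The
result resembles a prediction in the theory of dissipative quantum systems, due
to Schmid~\cite{Sch} and to Kane and Fisher~\cite{KF}: away from the free
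fermion point, a barrier becomes either transparent or opaque at large scales.

\begin{mainresult}[Thermodynamic limit]\label{res3}
Every sequence of orthogonal ensembles has a subsequence along which $\xi$
converges in law. For each such limit there is a deterministic set
$E\subset\R$ such that, almost surely, $\xi=1/2$ a.e.\ on $E$ and
$\xi\in\{0,1\}$ a.e.\ outside $E$. Up to a null set, $E$ contains every set on
which $\kappa$ stays bounded below along some sequence of scales tending to
zero.
\end{mainresult}

This is Theorem~\ref{thm:limit}. We call $E$ the \emph{fluid set}, and its
complement the \emph{frozen set}. The function $\xi$ is a Krein spectral shift,
as in~\cite{GS}, and $\xi=1/2$ is the reflectionless condition familiar from
Remling's theorem~\cite{Rem}.

\begin{mainresult}[Finitely many cuts]\label{res4}
Suppose that the eigenvalues approach a finite union of intervals $\Sigma$. The
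linear statistics follow the theta function law of $\Sigma$ if and only if
$E=\Sigma$ in every thermodynamic limit. A local doubling condition on the
weight guarantees that a set is fluid.
\end{mainresult}

The precise statements are Theorems~\ref{thm:theta} and~\ref{thm:criterion}.
The law is the one found in~\cite{Shc,BG}. It now applies to $C^{1,1}$
potentials whose equilibrium density may vanish to any order at isolated
points. It also survives multiplication of the weight by arbitrary
$n$-dependent measurable functions with uniform upper and lower bounds.

Our results concern linear statistics and ratios of partition functions. They
do not address spacing distributions, and they do not locate the phase of the
theta function, which depends on finer properties of the weight.

The paper is organised as follows. Section~\ref{sec:toda} derives the exact
formulae (Main Result~\ref{res1}). Section~\ref{sec:01} proves the zero--one law
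(Main Result~\ref{res2}). Section~\ref{sec:limit} describes the thermodynamic
limits (Main Result~\ref{res3} and the first part of Main Result~\ref{res4}).
Section~\ref{sec:criterion} gives the local criterion. One elementary integral
is evaluated in Appendix~\ref{app}.

\section{Orthogonal ensemble and averages of Toda $\tau$-functions}\label{sec:toda}

In this section $n$ and $\mu$ are fixed. We identify the law of $M$ given the
union of the spectra of $M$ and $\tilde M$, and solve the resulting model in
terms of $\xi$. This gives Main Result~\ref{res1}.

\subsection{Superposition of two spectra}

Let $\X$ be the $\sigma$-algebra generated by the union of the two spectra,
counted with multiplicity. Common eigenvalues can occur if $\mu$ has atoms. Let
$X=\{x_1<\dots<x_{2m}\}$ be the set of points that belong to exactly one
spectrum, and let $S\subset X$ be the $m$ points that belong to $M$. Define
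\[
P_o(z)=\prod_{j=1}^m(z-x_{2j-1}),\qquad P_e(z)=\prod_{j=1}^m(z-x_{2j}),\qquad
P=P_oP_e,\qquad \nu=\sum_{x\in X}\frac{\delta_x}{|P'(x)|}.
\]
Up to normalisation, $\nu$ is the spectral measure of the persymmetric Jacobi
matrix with spectrum $X$~\cite{dBG}. Its Toda $\tau$-functions are the Hankel
determinants
\[
T_k(f)=\det\Big(\int x^{a+b}e^{f}\,d\nu\Big)_{0\le a,b<k}
=\sum_{S'\subset X,\ |S'|=k}\Delta(S')^2\prod_{x\in S'}\frac{e^{f(x)}}{|P'(x)|}.
\]

\begin{theorem}\label{thm:super}
Given $\X$, the set $S$ is the $m$-point unitary ensemble with weight $\nu$.
For real measurable $f$ and $0\le j\le n$,
\begin{equation}\label{average}
\frac{\tau_{n+j}(e^f\mu)\,\tau_{n-j}(e^{-f}\mu)}{\tau_n(\mu)^2}
=\E\bigg[e^{-\sum_{x\in X}f(x)}\,\frac{T_{m+j}(2f)}{T_m(0)}\bigg].
\end{equation}
\end{theorem}

\begin{proof}
The numerator on the left is $1/(2n)!$ times an integral over $2n$ points. The
integrand is a sum over the ways of assigning $n+j$ of the points to the first
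factor. A configuration with a triple point contributes nothing, and each double
point must be shared between the two factors. The simple points split as
$S'\cup(X\setminus S')$ with $|S'|=m+j$. The double points contribute a factor
that does not depend on $f$, $j$ or $S'$. The remaining Vandermonde factors are
\begin{equation}\label{split}
|\Delta(S')\,\Delta(X\setminus S')|=|\Delta(X)|\,\Delta(S')^2\prod_{x\in S'}\frac1{|P'(x)|}.
\end{equation}
The case $j=0$, $f=0$ gives the first assertion. Dividing the sum over $S'$ by
its value in that case gives~\eqref{average}.
\end{proof}

\subsection{Explicit solution and ensemble observables}

The function $\xi$ is a.e.\ the indicator of $\bigcup_j(x_{2j-1},x_{2j})$. Hence
\[
R(z):=\frac{P_e(z)}{P_o(z)}=e^{\varphi(z)},\qquad
\varphi(z)=\int\frac{\xi(t)\,dt}{t-z},\qquad
\im\varphi(z)=\pi\xi(z)\quad(\im z>0).
\]
Both $R$ and $-1/R$ have non-negative imaginary part in the upper half-plane, so
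\begin{equation}\label{herglotz}
R(z)=1+\int\frac{d\rho_o(a)}{a-z},\qquad
-\frac1{R(z)}=-1+\int\frac{d\rho_e(b)}{b-z}.
\end{equation}
Here $\rho_o$ has mass $|P_e(a)/P_o'(a)|$ at each zero $a$ of $P_o$, and
$\rho_e$ has mass $|P_o(b)/P_e'(b)|$ at each zero $b$ of $P_e$. We set
\[
d\Gamma(a,b)=\frac{d\rho_o(a)\,d\rho_e(b)}{4(a-b)^2},\qquad
D(f)=\Tr f(M)-\Tr f(\tilde M),\qquad K_X(f)=\E\big[e^{D(f)/2}\mid\X\big].
\]
Note that $D(f)/2=\sum_Sf-\frac12\sum_Xf$, and that $\E[D(f)\mid\X]=0$ by
symmetry. A \emph{Miwa function} is a function
\begin{equation}\label{miwa}
f(x)=\sum_{i=1}^r\log\frac{z_i-x}{w_i-x}=\sum_{i=1}^r\int_{w_i}^{z_i}\frac{dv}{v-x},
\end{equation}
where the $2r$ points are distinct and non-real, $z_i$ and $w_i$ lie in the same
half-plane, and the integrals run along segments.

\begin{theorem}\label{thm:explicit}
For every Miwa function,
\begin{equation}\label{master}
K_X(f)=K_\xi(f):=
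\det\bigg(\frac{\cosh\frac12\big(\varphi(z_i)-\varphi(w_j)\big)}{z_i-w_j}\bigg)
\bigg/\det\bigg(\frac1{z_i-w_j}\bigg).
\end{equation}
For all functions $f$ and $g$,
\begin{equation}\label{cov}
\tfrac14\,\E[D(f)D(g)\mid\X]=\int\big(f(a)-f(b)\big)\big(g(a)-g(b)\big)\,d\Gamma(a,b).
\end{equation}
\end{theorem}

\begin{proof}
The case $m=0$ is trivial. Let $\pi_k$ be the monic orthogonal polynomials of
$\nu$, with squared norms $N_k$. The sign of $P'(x_i)$ is $(-1)^i$. Therefore
$P_o\nu$ has mass $1/P_e'$ at the zeros of $P_e$, and $P_e\nu$ has mass
$-1/P_o'$ at the zeros of $P_o$. By partial fractions,
\begin{equation}\label{cauchy}
\int\frac{P_o(x)\,d\nu(x)}{w-x}=\frac1{P_e(w)},\qquad
\int\frac{P_e(x)\,d\nu(x)}{w-x}=-\frac1{P_o(w)}.
\end{equation}
Expanding at $w=\infty$ gives the formulae of~\cite[Lemma 3.3]{GTVZ} for the
middle polynomials:
\begin{equation}\label{middle}
\pi_m=\frac{P_o+P_e}2,\qquad \frac{\pi_{m-1}}{N_{m-1}}=\frac{P_o-P_e}2 .
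\end{equation}
The Christoffel--Darboux kernel is thus
$k(a,b)=\big(P_e(a)P_o(b)-P_o(a)P_e(b)\big)/(2(a-b))$. It vanishes at distinct
points of $X$ whose indices have the same parity. For a zero $a$ of $P_o$ and a
zero $b$ of $P_e$, we get $k(a,b)^2\nu(a)\nu(b)=\Gamma(a,b)$. The covariance of
$\sum_Sf$ and $\sum_Sg$ in a unitary ensemble is
$\frac12\iint(f(a)-f(b))(g(a)-g(b))\,k(a,b)^2\,d\nu\,d\nu$, which
proves~\eqref{cov}.

Put $P_S(z)=\prod_{x\in S}(z-x)$. We use two identities that hold in every
unitary ensemble~\cite{SF,BOS}:
\begin{gather*}
\E\prod_i\frac{P_S(z_i)}{P_S(w_i)}
=\det\bigg(\frac{\E[P_S(z_i)/P_S(w_j)]}{z_i-w_j}\bigg)\bigg/\det\bigg(\frac1{z_i-w_j}\bigg),\\
\E\frac{P_S(z)}{P_S(w)}=\frac1{N_{m-1}}\int
\frac{\pi_m(z)\pi_{m-1}(x)-\pi_{m-1}(z)\pi_m(x)}{w-x}\,d\nu(x).
\end{gather*}
By~\eqref{cauchy} and~\eqref{middle}, the last expression equals
\[
\frac12\bigg(\frac{P_o(z)}{P_o(w)}+\frac{P_e(z)}{P_e(w)}\bigg)
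=\frac{P_o(z)e^{\varphi(z)/2}}{P_o(w)e^{\varphi(w)/2}}\,
\cosh\frac{\varphi(z)-\varphi(w)}2 .
\]
The prefactors come out of the determinant, and their product is
$\exp(\frac12\sum_Xf)$. This proves~\eqref{master}.
\end{proof}

\begin{corollary}\label{cor:trace}
Let $c_k=\int t^k\xi(t)\,dt$. Then $\kappa(z)=\E\sin^2\pi\xi(z)$. Whenever the
left hand sides are defined,
\begin{equation}\label{trace}
\Var\Tr M=\frac{\E c_0^2}2,\qquad
\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2}=\frac{\E c_0}2,\qquad
\frac{\tau_{n+2}\tau_{n-2}}{\tau_n^2}=\E\Big[\frac{c_0c_2-c_1^2}4-\frac{c_0^4}{48}\Big].
\end{equation}
\end{corollary}

\begin{proof}
Let $G_z(a,b)=\frac1{z-a}-\frac1{z-b}=\frac{a-b}{(z-a)(z-b)}$.
From~\eqref{herglotz} we obtain
\begin{equation}\label{local}
\int|G_z|^2\,d\Gamma=\frac{\im R\,\im(-1/R)}{4y^2}=\frac{\sin^2\pi\xi(z)}{4y^2},\qquad
\int G_z^2\,d\Gamma=\frac{R'\,(-1/R)'}4=\frac{\varphi'(z)^2}4 .
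\end{equation}
Both $\rho_o$ and $\rho_e$ have total mass $c_0$, and
$\Var\Tr f(M)=\frac12\E|D(f)|^2$. With~\eqref{cov}, this gives the formulae for
$\kappa$ and $\Var\Tr M$.

By~\eqref{middle}, $N_{m-1}=2/c_0$ and $\pi_m^2\nu=(\rho_o+\rho_e)/4$. Expanding
$R-1/R=2\sinh\varphi$ at infinity shows that the first three moments of this
measure are $c_0/2$, $c_1/2$ and $c_2/2+c_0^3/12$. Thus $N_m=c_0/2$, and the
three-term recurrence gives
\[
N_mN_{m+1}=\frac{c_0}2\Big(\frac{c_2}2+\frac{c_0^3}{12}\Big)-\frac{c_1^2}4
-\frac{N_m^3}{N_{m-1}}=\frac{c_0c_2-c_1^2}4-\frac{c_0^4}{48}.
\]
Now apply~\eqref{average} with $f=0$, using
$T_{m+j}(0)/T_m(0)=N_m\cdots N_{m+j-1}$.
\end{proof}

\begin{remark}
For an even weight and matrices of order $2n$, the first and third quantities
in~\eqref{trace} are the order parameters $w^0_nw^1_n$ and $(w^0_n)^2$
of~\cite{BDM}. The second connects the even and odd sequences. Since the two
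copies are independent, all three are integrals of squared correlations of
$\sigma$. For example, $\E\xi(x)=\frac12\big(1-(\E\sigma(x))^2\big)$ for a.e.\ $x$.
\end{remark}

\subsection{Continuity in the order parameter}

Let $u(x)=(x-i)/(x+i)$. For $A\subset\R$ define
\[
\|f\|_A=\sup_{a\ne b\in A}\frac{|f(a)-f(b)|}{|u(a)-u(b)|}.
\]
The next lemma uses a comparison of variances that is standard for unitary
ensembles~\cite{BD}.

\begin{lemma}\label{lem:cont}
\begin{enumerate}[$(i)$]
\item If $X\subset A$, then $|K_X(f)|\le\exp(\|f\|_A^2/2)$.
\item $\Var\Tr f(M)\le2\kappa(i)\|f\|_\R^2$.
\item Up to additive constants, every Laurent polynomial in $u$ is a limit of
Miwa functions, locally uniformly on the Riemann sphere minus $\{\pm i\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Since $|K_X(f)|\le K_X(\re f)$, we may take $f$ real. The function
$\log K_X(\lambda f)$ and its derivative vanish at $\lambda=0$. Its second
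derivative is the variance of $\sum_Sf$ in the unitary ensemble with weight
$e^{\lambda f}\nu$. By the covariance formula, this is at most $\|f\|_A^2$ times
the variance of $\sum_Su$. The latter equals $\|(1-\Pi)u\Pi\|_{HS}^2$, where
$\Pi$ projects on the polynomials of degree less than $m$. The operator
$(1-\Pi)u\Pi$ has rank and norm at most one.

$(ii)$ By~\eqref{cov}, $\Var\Tr f(M)\le\|f\|_\R^2\Var\Tr u(M)$, and
$\Var\Tr u(M)=2\kappa(i)$.

$(iii)$ We have $tu^k=\lim_{N\to\infty}N\log(1+tu^k/N)$. For $k>0$, the rational
function $1+tu^k/N$ has its poles at $-i$ and its zeros near $-i$. For $k<0$
the same holds with $i$. A small perturbation makes all the points distinct.
\end{proof}

The difference $\varphi(z)-\varphi(w)$ is the integral of $\xi$ against an $L^1$
function. Hence $K_\xi(f)$ in~\eqref{master} is defined for every measurable
$\xi:\R\to[0,1]$, and is weak-$*$ continuous in $\xi$. By part $(i)$ and
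Cauchy's estimate, the functionals $K_X$ with $X\subset A$ are uniformly
Lipschitz on $\|\cdot\|_A$-bounded sets. Therefore, if $X_k\subset A$,
$\xi_k\to\xi$ weak-$*$, and $\|f_l-f\|_A\to0$ for Miwa functions $f_l$, then
\begin{equation}\label{extend}
\lim_{k\to\infty}K_{X_k}(f)=\lim_{l\to\infty}K_\xi(f_l)=:K_\xi(f).
\end{equation}
This applies to every $f\in C^1_c(\R)$, by part $(iii)$ and the density of
trigonometric polynomials in $C^1$ of the circle.

\section{A zero--one law for the fluctuations}\label{sec:01}

This section proves Main Result~\ref{res2}. The idea is that fluctuations on
many scales make the parity of the number of eigenvalues in an interval
uniformly random. A random parity forces $\xi(z)$ to be near $1/2$, which is the
GOE value. Throughout the section, $c$, $C$, $C_1$ and $C_2$ are positive
absolute constants.

\subsection{The two phases}

Put $\zeta=\sigma\tilde\sigma=1-2\xi$ and
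\begin{equation}\label{h}
h(z)=\E\,\zeta(z)^2=\iint\big(\E[\sigma(s)\sigma(t)]\big)^2\,d\omega_z(s)\,d\omega_z(t).
\end{equation}
Since $1-\kappa(z)=\E\sin^2(\pi\zeta(z)/2)$, we have
\begin{equation}\label{hkappa}
h\le1-\kappa\le\frac{\pi^2}4\,h,\qquad\text{and hence}\qquad
\kappa(1-\kappa)\le\frac{\pi^2}4\,h(1-h).
\end{equation}

\begin{proposition}\label{prop:phases}
Let $M_k$ be any sequence of orthogonal ensembles, let $z_k=x_k+iy_k$ with
$y_k>0$, and let $f\in C^1_c(\R)$ be real. Let $Y_k$ be
$\Tr f((M_k-x_k)/y_k)$ minus its mean. If $\kappa_k(z_k)\to0$, then $Y_k\to0$ in
$L^2$. If $\kappa_k(z_k)\to1$, then $Y_k$ converges in law to a centred Gaussian
variable of variance $2Q_0(f)$, where
\[
Q_0(f)=\frac1{4\pi^2}\iint\Big(\frac{f(a)-f(b)}{a-b}\Big)^2da\,db .
\]
\end{proposition}

\begin{proof}
After an affine change of variable we may take $z_k=i$. The first assertion is
then Lemma~\ref{lem:cont}$(ii)$. In the second case $h_k(i)\to0$. The integrand
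in~\eqref{h} is non-negative and $d\omega_z/d\omega_i$ is bounded, so
$h_k(z)\to0$ for every $z$. Hence $\xi_k\to1/2$ weak-$*$ in probability.

For $\xi\equiv1/2$, the hyperbolic cosine in~\eqref{master} is $1$ for points in
the same half-plane and $0$ otherwise. Cauchy's determinant formula gives
\[
K_{1/2}(f)=\prod_{\im z_i>0>\im z_j}
\frac{(z_i-w_j)(w_i-z_j)}{(z_i-z_j)(w_i-w_j)}=e^{Q_0(f)/2}
\]
for Miwa functions. The last equality holds because the bilinear form of $Q_0$,
evaluated on $(z-x)^{-1}$ and $(w-x)^{-1}$, is $-(z-w)^{-2}$ for opposite
half-planes and $0$ otherwise. Since $|Q_0(f)|\le\|f\|_\R^2$, the identity
$K_{1/2}=e^{Q_0/2}$ extends to $C^1_c(\R)$. By~\eqref{extend},
\[
\E e^{i\lambda D(f)}=\E K_{X_k}(2i\lambda f)\longrightarrow e^{-2\lambda^2Q_0(f)} .
\]
The $Y_k$ are centred and bounded in $L^2$. For any limit law, the difference
of two independent copies is Gaussian with variance $4Q_0(f)$. By Cram\'er's
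theorem, the limit law is itself Gaussian, with variance $2Q_0(f)$.
\end{proof}

\subsection{Loss of parity}

In this subsection $X$ is fixed. Define
\begin{gather*}
q(z)=\sin^2\pi\xi(z),\qquad p(z)=y^2|\varphi'(z)|^2=\pi^2y^2|\nabla\xi(z)|^2,\\
\bar q(s,y)=\int_0^yq(s+iv)\,\frac{dv}v,\qquad
\bar p(s,y)=\int_0^yp(s+iv)\,\frac{dv}v .
\end{gather*}
The function $\xi(z)$ is harmonic with values in $[0,1]$. So $q$ and $p$ are
bounded, and Lipschitz for the hyperbolic metric, with absolute constants. The
Carleson estimate for bounded harmonic functions~\cite[Section VI.3]{Gar} reads
\begin{equation}\label{carleson}
\int_J\bar p(s,|J|)\,ds\le C|J|\qquad\text{for every bounded interval }J .
\end{equation}
For distinct $s,t\notin X$, let $\mathcal V(s,t)$ be the conditional variance of
the number of points of $S$ between $s$ and $t$.

\begin{lemma}\label{lem:geodesic}
With $d=|s-t|$, we have
$32\,\mathcal V(s,t)\ge\bar q(s,d)-3\bar p(s,d)-3\bar p(t,d)-C$.
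\end{lemma}

\begin{proof}
Appendix~\ref{app} shows that, for distinct non-zero real numbers $a$ and $b$,
\begin{equation}\label{key}
\int_0^\infty\Big(|G_{iy}(a,b)|^2+3\re\big(G_{iy}(a,b)^2\big)\Big)\,y\,dy\le8\cdot\one_{\{ab<0\}} .
\end{equation}
Suppose $0\notin X$, and integrate this against $\Gamma$. By~\eqref{cov}
and~\eqref{local}, the variance of $|S\cap(0,\infty)|$ is at least
$\frac1{32}\int_0^\infty(q-3p)(iy)\,dy/y$.

A M\"obius automorphism of the half-plane, with its pole outside $X$, multiplies
$|\Delta(S)\Delta(X\setminus S)|$ by a factor independent of $S$, because both
sets have $m$ points. It carries $\xi$ to the function $\xi$ or $1-\xi$ of the
image set, and so it preserves $q$ and $p$. Sending $\{s,t\}$ to $\{0,\infty\}$,
we obtain
\[
32\,\mathcal V(s,t)\ge\int_\gamma(q-3p)\,d\ell,
\]
where $\gamma$ is the hyperbolic geodesic from $s$ to $t$ and $\ell$ is
arclength. Consider the point of $\gamma$ at distance $\ell$ from the summit, on
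the side of $s$. It lies within hyperbolic distance $Ce^{-\ell}$ of
$s+ide^{-\ell}$. Thus the integral over that half of $\gamma$ differs from
$\bar q(s,d)-3\bar p(s,d)$ by at most $C$. The same holds for $t$, and
$\bar q(t,d)\ge0$.
\end{proof}

The number of points of a unitary ensemble in an interval is distributed as a
sum of independent Bernoulli variables~\cite{HKPV}. Since
$|1-2\lambda|\le e^{-2\lambda(1-\lambda)}$ on $[0,1]$, it follows that
\begin{equation}\label{parity}
\big|\E[\sigma(s)\sigma(t)\mid\X]\big|\le e^{-2\mathcal V(s,t)}
\qquad\text{for a.e.\ }(s,t).
\end{equation}
For $0<\varepsilon\le1$ set
\[
\mathcal A(z)=\iint\big|\E[\sigma(s)\sigma(t)\mid\X]\big|\,d\omega_z(s)\,d\omega_z(t),\qquad
B_\varepsilon=\big\{z:\ 1-\zeta(z)^2\ge\varepsilon,\ \mathcal A(z)\ge\varepsilon\big\}.
\]
At points of $B_\varepsilon$ the conditional ensemble fluctuates, but its parity
is not yet random. The next lemma shows that such points are rare.

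\begin{lemma}\label{lem:packing}
For every $X$ and every bounded interval $I$,
\[
\int_I\int_0^{|I|}\one_{B_\varepsilon}(x+iy)\,\frac{dy}y\,dx\le C\varepsilon^{-11}|I| .
\]
\end{lemma}

\begin{proof}
Let $z=x+iy\in B_\varepsilon$, $L=32/\varepsilon$ and $J=[x-Ly,x+Ly]$.
By~\eqref{parity}, the pairs $(s,t)$ with
$\mathcal V(s,t)\le\frac12\log(2/\varepsilon)$ have
$\omega_z\otimes\omega_z$-measure at least $\varepsilon/2$. We discard three sets
of pairs, using that the density of $\omega_z$ is at most $1/(\pi y)$.
\begin{itemize}
\item Pairs with a coordinate outside $J$ have measure at most $\varepsilon/16$.
\item Pairs with $|s-t|<y/L$ have measure at most $\varepsilon/32$.
\item Pairs with a coordinate in $J$ at which
$\bar p(\cdot,|J|)>C_1\varepsilon^{-2}$ have measure at most $\varepsilon/16$,
by~\eqref{carleson}, if $C_1$ is large enough.
\end{itemize}
The remaining pairs have measure at least $\varepsilon/4$. For each of them,
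Lemma~\ref{lem:geodesic} and the bound $q\le1$ give
\[
\bar q(s,y)\le\bar q(s,|s-t|)+\log L\le C_2\varepsilon^{-2}.
\]
Hence $\bar q(s,y)\le C_2\varepsilon^{-2}$ on a set of $s\in J$ of Lebesgue
measure at least $\pi y\varepsilon/4$.

Next, $1-|\zeta(z)|\ge\varepsilon/2$. Harnack's inequality for $1\pm\zeta$ gives
$1-|\zeta(s+iy)|\ge c\varepsilon^3$ for $s\in J$. Since
$q=\cos^2(\pi\zeta/2)\ge(1-|\zeta|)^2$, we get $q(s+iy)\ge c\varepsilon^6$ on
$J$. Put
\[
\Phi(s,y)=q(s+iy)\,\one_{\{\bar q(s,y)\le C_2\varepsilon^{-2}\}} .
\]
We have shown that
\[
\one_{B_\varepsilon}(x+iy)\le\frac{C\varepsilon^{-7}}y\int_{|s-x|\le Ly}\Phi(s,y)\,ds .
\]
Integrate over $x\in I$ and $y\le|I|$. Then $s$ ranges over an interval $I'$ of
length at most $3L|I|$, and the integral in the statement is at most
\[
C\varepsilon^{-7}\cdot2L\int_{I'}\int_0^\infty\Phi(s,y)\,\frac{dy}y\,ds .
\]
The inner integral is at most $C_2\varepsilon^{-2}$, because
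$\partial_y\bar q(s,y)=q(s+iy)/y$. The lemma follows.
\end{proof}

\subsection{Three copies}

So far we have used only the conditional law of one pair. We now use the
independence of the copies.

\begin{theorem}\label{thm:01}
For every weight, every $n$ and every bounded interval $I$,
\begin{equation}\label{mainh}
\int_I\int_0^{|I|}\big(h(1-h)\big)^{12}(x+iy)\,\frac{dy}y\,dx\le C|I| .
\end{equation}
In particular,~\eqref{main} holds.
\end{theorem}

\begin{proof}
Fix $z$, and take three independent copies with sign functions
$\sigma_1,\sigma_2,\sigma_3$. Put $\zeta_{ij}=\int\sigma_i\sigma_j\,d\omega_z$
and $g_i=\E[\zeta_{ij}^2\mid\sigma_i]$, which does not depend on $j\ne i$. The
variables $g_1$ and $g_2$ are independent, lie in $[0,1]$, and have mean $h$.
Therefore
\begin{align*}
h(1-h)&=\E\big[g_1(1-g_2)(1-\zeta_{12}^2)\big]+\E\big[g_1(1-g_2)\zeta_{12}^2\big]\\
&\le\E\big[g_1(1-\zeta_{12}^2)\big]+\E\big[(1-g_2)\zeta_{12}^2\big]
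=2\,\E\big[g_1(1-g_1)\big]=2\,\E\big[(1-\zeta_{12}^2)\,\zeta_{13}^2\big].
\end{align*}
Let $\X$ refer to the first two copies. Then $\zeta_{12}=\zeta(z)$ is
$\X$-measurable, while
\[
\E[\zeta_{13}^2\mid\X,\sigma_3]
=\iint\sigma_3(s)\sigma_3(t)\,\E[\sigma_1(s)\sigma_1(t)\mid\X]\,d\omega_z(s)\,d\omega_z(t)
\le\mathcal A(z).
\]
Hence $h(1-h)\le2\E Z$, where $Z=(1-\zeta(z)^2)\mathcal A(z)\in[0,1]$. If
$Z\ge\varepsilon$, then $z\in B_\varepsilon$. Jensen's inequality gives
\[
\big(h(1-h)\big)^{12}\le2^{12}\,\E Z^{12}
\le C\int_0^1\varepsilon^{11}\,\PP(z\in B_\varepsilon)\,d\varepsilon .
\]
Integrating in $z$ and applying Lemma~\ref{lem:packing} proves~\eqref{mainh}.
Inequality~\eqref{main} then follows from~\eqref{hkappa}.
\end{proof}

\begin{remark}\label{rem:sharp}
Both phases occur: a weight with exactly $n$ atoms has $\kappa\equiv0$, and the
bulk of the GOE has $\kappa\to1$ on mesoscopic scales. We have not tried to
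optimise the exponent $12$.

The theorem has no analogue for the unitary ensemble, where the corresponding
quantity is $4y^2\Var\Tr(z-M)^{-1}$. Fix $0<\alpha<1/2$, and take
$x_{2j-1}=j/m$ and $x_{2j}=(j+\alpha)/m$. For the $m$-point unitary ensemble
with weight $\nu$, this quantity equals $\sin^2\pi\xi(z)$ by~\eqref{local}. As
$m\to\infty$ it tends to $\sin^2\big(\pi\alpha\,\omega_z([0,1])\big)$, whose
boundary value on $(0,1)$ lies strictly between $0$ and $1$. The integral
in~\eqref{main} with $I=[0,1]$ therefore tends to infinity, whatever the
exponent.
\end{remark}

\section{Thermodynamic limit of the orthogonal ensemble}\label{sec:limit}

We now let the size and the weight vary freely. The set of measurable functions
$\R\to[0,1]$ is weak-$*$ compact and metrisable. Every sequence of ensembles
$M_k$ therefore has a subsequence along which $\xi_k$ converges in law to a
random function $\xi$. We call any such $\xi$ a \emph{thermodynamic limit} of
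the sequence. By~\eqref{extend}, it determines the limiting law of $D(f)$ for
every $f\in C_c^1(\R)$.

\subsection{Fluid and frozen sets}

The following theorem is Main Result~\ref{res3}.

\begin{theorem}\label{thm:limit}
Suppose that $\xi_k\to\xi$ in law. There is a deterministic Borel set $E$ such
that
\begin{enumerate}[$(i)$]
\item almost surely, $\xi=1/2$ a.e.\ on $E$ and $\xi\in\{0,1\}$ a.e.\ outside $E$;
\item $\lim_{y\downarrow0}\lim_{k\to\infty}\kappa_k(x+iy)=\one_E(x)$ for a.e.\ $x$;
\item for every sequence of positive numbers $y_k\to0$, almost every $x$ with
$\liminf_k\kappa_k(x+iy_k)>0$ belongs to $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
The functions $h_k$ and $\kappa_k$ converge locally uniformly to
$h(z)=\E\zeta(z)^2$ and $\E\sin^2\pi\xi(z)$, where $\zeta=1-2\xi$. By Fatou's
lemma, $h$ satisfies~\eqref{mainh}. Poisson integrals converge a.e.\ to their
boundary values, so $h(x+iy)\to\E\zeta(x)^2$ for a.e.\ $x$ as $y\downarrow0$.
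Since $dy/y$ is not integrable at $0$, this limit equals $0$ or $1$ a.e. Let $E$
be the set where it equals $0$. Parts $(i)$ and $(ii)$ follow from Fubini's
theorem and dominated convergence.

For $(iii)$, note that $\zeta_k(z+iy_k)=\int\zeta_k(t+iy_k)\,d\omega_z(t)$.
Jensen's inequality and~\eqref{hkappa} give
\[
h_k(z+iy_k)\le1-\int\kappa_k(t+iy_k)\,d\omega_z(t).
\]
By Fatou's lemma, $\int\liminf_k\kappa_k(t+iy_k)\,d\omega_z(t)\le1-h(z)$. Taking
boundary values, we find $\liminf_k\kappa_k(x+iy_k)\le\one_E(x)$ a.e.
\end{proof}

\subsection{Finitely many cuts}

Let $\Sigma=I_0\cup\dots\cup I_g$ be a union of disjoint non-degenerate compact
intervals, ordered from left to right. Consider the hyperelliptic curve branched
at their endpoints, and identify its first sheet with the complement of $\Sigma$
in the Riemann sphere. Take anticlockwise loops around $I_1,\dots,I_g$ as
$a$-cycles. Choose the $b$-cycles so that the period matrix is $iT$, with $T$
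real and positive definite. Let $v=(v_1,\dots,v_g)$ be the normalised
holomorphic differentials. Let $B(z,w)\,dz\,dw$ be the fundamental
bidifferential with vanishing $a$-periods, and put
$B_0(z,w)=B(z,w)-(z-w)^{-2}$. For $f$ analytic near $\Sigma$, define
\[
U(f)=\oint f\,v,\qquad
Q(f)=\frac1{(2\pi i)^2}\oint\!\oint f(z)f(w)B_0(z,w)\,dz\,dw,
\]
with contours encircling $\Sigma$ anticlockwise.

\begin{definition}
A sequence $M_k$ obeys the \emph{theta law} of $\Sigma$ if each subsequence has
a further subsequence, and a vector $\eta\in\R^g$, with the following property.
For every real $f\in C_c^1(\R)$ that is analytic near $\Sigma$,
\[
\Tr f(M_k)-\E\Tr f(M_k)\ \longrightarrow\ Y+U(f)\cdot(l-\E l)\qquad\text{in law}.
\]
Here $Y$ is centred Gaussian with variance $2Q(f)$, and $l\in\Z^g$ is
independent of $Y$, with
$\PP(l)\propto\exp\big(-\frac\pi2(l-\eta)\cdot T(l-\eta)\big)$.
\end{definition}

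For $g=0$ this is a central limit theorem with the variance of the GOE.

\begin{theorem}\label{thm:theta}
Suppose that each neighbourhood of $\Sigma$ contains the spectrum of $M_k$ with
probability tending to one. Then $M_k$ obeys the theta law of $\Sigma$ if and
only if $E=\Sigma$, up to a null set, in every thermodynamic limit.
\end{theorem}

\begin{proof}
In any limit, $\xi$ vanishes outside the convex hull of $\Sigma$, and on each gap
it is identically $0$ or identically $1$. In particular $E\subset\Sigma$.

Assume first that $E=\Sigma$. Then $\xi$ jumps by $\pm1/2$ at each endpoint, with
$g+1$ jumps of each sign. So $e^{2\varphi}$ is a ratio of two monic polynomials
of degree $g+1$, whose zeros partition the branch points. We use two formulae
from Fay~\cite[p.~13 and Corollary 2.19]{Fay}. Let $e(z,w)$ be the prime form in
the coordinate $z$, divided by $z-w$ and normalised by $e(z,z)=1$, so that
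$B_0=\partial_z\partial_w\log e$. The partition determines an even
half-integer characteristic $\delta$, with $\theta[\delta](0)\ne0$, such that
\[
\cosh\frac{\varphi(z)-\varphi(w)}2=\frac{\theta[\delta](\int_w^zv)}{\theta[\delta](0)\,e(z,w)}
\]
outside the convex hull of $\Sigma$. Fay's determinant identity then
turns~\eqref{master} into
\[
K_\xi(f)=\frac{\prod_{i<j}e(z_i,z_j)\,e(w_i,w_j)}{\prod_{i,j}e(z_i,w_j)}\;
\frac{\theta[\delta]\big(\sum_i\int_{w_i}^{z_i}v\big)}{\theta[\delta](0)} .
\]
For a Miwa function, Cauchy's formula gives
$U(f)=2\pi i\sum_i\int_{w_i}^{z_i}v$ and
$Q(f)=\sum_{i,j}\int_{w_i}^{z_i}\int_{w_j}^{z_j}B_0$. Hence
\begin{equation}\label{thetaK}
K_\xi(f)=e^{Q(f)/2}\,
\frac{\sum_{d\in\Lambda}\pm\,e^{-\pi d\cdot Td/4+d\cdot U(f)/2}}
{\sum_{d\in\Lambda}\pm\,e^{-\pi d\cdot Td/4}},
\end{equation}
where $\Lambda$ is a coset of $2\Z^g$ in $\Z^g$ determined by $\xi$. By Runge's
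theorem, Lemma~\ref{lem:cont}$(iii)$ and~\eqref{extend}, with $A$ a small
neighbourhood of $\Sigma$, the formula extends to all $f\in C^1_c(\R)$ analytic
near $\Sigma$.

Let $\chi_j\in C_c^1(\R)$ equal $1$ near $I_j$ and $0$ near the other intervals.
Then $U(\chi_j)$ is the $j$-th unit vector for $1\le j\le g$, and $\chi_j$ lies
in the kernel of $Q$. Let $l$ and $\tilde l$ count the eigenvalues of the two
copies near $I_1,\dots,I_g$. We subtract from both the same deterministic integer
vector, so that they are tight; this is possible by Lemma~\ref{lem:cont}$(ii)$.
For $f=2i\sum_js_j\chi_j$, the expression~\eqref{thetaK} is a limit of
characteristic functions of $l-\tilde l$. Its Fourier coefficients are thus
non-negative, and the signs may be omitted.

Pass to a subsequence along which the law of $l$ converges, with limit $\varpi$.
Given a real test function $f$, put $f_0=f-\sum_jU_j(f)\chi_j$. Then $U(f_0)=0$
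and $Q(f_0)=Q(f)$. Let $Y$ and $\tilde Y$ be the centred traces of $f_0$ for the
two copies, and consider any joint limit of $(\xi,l,\tilde l,Y,\tilde Y)$. Before
the limit, $\xi$ and $l+\tilde l$ are $\X$-measurable. We may therefore
apply~\eqref{thetaK} to $2i(\lambda f_0+\sum_js_j\chi_j)$, conditionally on
$\xi$ and $l+\tilde l$. Under this conditioning, $Y-\tilde Y$ is centred
Gaussian with variance $4Q(f)$. It is independent of $d=l-\tilde l$, which has
weights $e^{-\pi d\cdot Td/4}$ on $\Lambda$. Necessarily
$\Lambda=l+\tilde l+2\Z^g$.

Set $\psi(l)=\varpi(l)e^{\pi l\cdot Tl/2}$. By the parallelogram law,
$\psi(l)\psi(\tilde l)$ depends only on $l+\tilde l$. If $\psi(l_0)>0$, then
$\psi(l)\psi(2l_0-l)=\psi(l_0)^2$, so $\psi$ is positive everywhere. Thus
$\log\psi$ is affine, and $\varpi$ has the required form.

Moreover, $Y-\tilde Y$ is independent of $(l,\tilde l)$. Given $(l,\tilde l)$,
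the variables $Y$ and $\tilde Y$ are independent. Conditioning on equal values
and using Cram\'er's theorem shows that $Y$ given $l$ is Gaussian with variance
$2Q(f)$. Conditioning on unequal values shows that its mean does not depend on
$l$. The means converge because the variances are bounded. This proves the theta
law.

Conversely, assume the theta law. Apply it to the real and imaginary parts of
$(z-x)^{-1}$, cut off away from $\Sigma$. Lower semicontinuity of the variance
gives
\[
\liminf_{k\to\infty}\kappa_k(z)\ge4y^2B_0(z,\bar z)=1+4y^2B(z,\bar z).
\]
As $z$ approaches an interior point of $\Sigma$, the points $z$ and $\bar z$
approach different points of the curve, so $B(z,\bar z)$ stays bounded.
Theorem~\ref{thm:limit}$(ii)$ now gives $E=\Sigma$.
\end{proof}

\begin{remark}
Suppose in addition that the weights are supported in a fixed bounded set, and
let $\gamma_j$ be the length of the gap between $I_{j-1}$ and $I_j$. Along the
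subsequences above, Corollary~\ref{cor:trace} gives
\[
\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2}\longrightarrow
\frac{|\Sigma|}4+\frac14\sum_{j=1}^g\gamma_j\Big(1-\big(\E(-1)^{l_j+\dots+l_g}\big)^2\Big).
\]
The other order parameters in~\eqref{trace} likewise converge to explicit
functions of $\eta\in\R^g/\Z^g$. Multiplying the weight by a constant near each
interval shifts $\eta$ by an arbitrary vector.
\end{remark}

\section{A local criterion for the fluid phase}\label{sec:criterion}

By Theorem~\ref{thm:limit}, a set is fluid as soon as it fails to be completely
frozen. It is therefore enough to move one eigenvalue at a bounded cost. This
gives the second part of Main Result~\ref{res4}.

\begin{theorem}\label{thm:criterion}
Let $M_n$ have order $n$ and weight $d\mu_n=e^{-nV_n}d\nu_n$. Suppose that the
empirical measure of its eigenvalues converges weakly in probability to a
deterministic measure $\mu_*$. Let $F$ be a Borel set on which $d\mu_*/dx>0$
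a.e. Assume that there are positive constants $C_0$, $C_*$ and $\delta$,
independent of $n$, such that $V_n(x)+C_0x^2/2$ is finite and convex on a fixed
open interval containing $F$, and
\begin{equation}\label{doubling}
\nu_n([t-2r,t+2r])\le C_*\min\big\{\nu_n((t-\tfrac r2,t)),\ \nu_n((t,t+\tfrac r2))\big\}
\end{equation}
for $t\in F$ and $0<r\le\delta$. Then $F\subset E$, up to a null set, in every
thermodynamic limit.
\end{theorem}

\begin{proof}
Suppose that $F\setminus E$ has positive measure for some limit, and work along
the corresponding subsequence. Let $\epsilon>0$. Choose a small interval $J$
around a typical point of $F\setminus E$, and write $\langle\cdot\rangle$ for the
average over $t\in J$. By Lebesgue's differentiation theorem and
Theorem~\ref{thm:limit}$(i)$, we can arrange that $|J\setminus F|\le\epsilon|J|$
and $\E|\langle\zeta\rangle|\ge1-\epsilon$. For large $n$, fixing a suitable value
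of $\tilde M_n$ gives a deterministic sign function $\sigma_0$ such that
$\alpha=\langle\sigma\sigma_0\rangle$ satisfies $\E|\alpha|\ge1-2\epsilon$.

Call $t$ \emph{aligned} if $\alpha\sigma(t)\sigma_0(t)\ge1/2$, and
\emph{reversed} if this quantity is negative. The reversed points occupy at most
a fraction $(1-|\alpha|)/2$ of $J$, and $\PP(|\alpha|<1/2)\le4\epsilon$. Hence
\begin{equation}\label{reversed}
\langle\PP(t\text{ reversed})\rangle\le\epsilon,\qquad
\langle\PP(t\text{ not aligned})\rangle\le5\epsilon .
\end{equation}
Let $a<t<b$ be the eigenvalues adjacent to $t$, when both exist, and put
$W(s)=e^{-nV_n(s)}\prod_{\lambda_i\ne a,b}|s-\lambda_i|$. Let $\Omega_t$ be the
event that
\begin{itemize}
\item $t$ is aligned and lies in the middle third of $(a,b)$;
\item $b-a\le\min\{\delta,|J|/8\}$, and $W$ is log-concave on $[a,b]$.
\end{itemize}

For a.e.\ $t\in F$, the second condition has probability tending to one. Indeed,
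$\mu_*$ has a positive derivative at $t$, so $b-a\to0$ in probability. If
$b-a\le\rho$, then on $[a,b]$
\[
(\log W)''\le nC_0-\frac{\#\{i:|\lambda_i-t|<\rho\}-2}{4\rho^2}
\]
in the sense of distributions. For small fixed $\rho$, the right hand side is
negative with probability tending to one.

Almost every point of $F$ lies in the support of $\mu_*$. So the gaps between
consecutive eigenvalues in $J$ cover at least a fraction $1-\epsilon-o(1)$ of
$J$, and their middle thirds cover a third of that.
With~\eqref{reversed}, we obtain
\begin{equation}\label{lower}
\liminf_{n}\,\langle\one_F(t)\,\PP(\Omega_t)\rangle\ge\tfrac13-7\epsilon .
\end{equation}

Now fix $t\in F\cap J$, and consider the part of $\Omega_t$ on which
$W(a)\le W(b)$. Fix all eigenvalues except $a$. This fixes $b$, $W$ and $r=b-t$.
Let $H\subset[t-2r,t)$ be the set of admissible positions of $a$. If $a\in H$
and $a'\in(t,t+r/2)$, log-concavity gives $W(a')\ge W(a)$. Also $b-a\le3r$ and
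$b-a'\ge r/2$. By~\eqref{doubling},
\[
\int_HW(a)(b-a)\,d\nu_n(a)\le6C_*\int_{(t,t+r/2)}W(a')(b-a')\,d\nu_n(a').
\]
Moving $a\in H$ to $a'$ flips $\sigma(t)$ and changes $\alpha$ by at most $1/4$.
So if $H$ is non-empty, $t$ is reversed in every configuration on the right. In
such a configuration $a'$ is the first eigenvalue above $t$, so no configuration
is counted twice. Integrating over the other eigenvalues, and treating the case
$W(a)>W(b)$ symmetrically, we get
\[
\PP(\Omega_t)\le12C_*\,\PP(t\text{ reversed}).
\]
With~\eqref{reversed} and~\eqref{lower}, this yields
$\frac13-7\epsilon\le12C_*\epsilon$, which is false for small $\epsilon$.
\end{proof}

Condition~\eqref{doubling} holds for every doubling measure, including singular
ones. It is preserved, with a new constant, under multiplication by functions
with uniform upper and lower bounds. We record one consequence.

\begin{corollary}
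Let $V$ be continuous on a compact interval $J$, with $V(x)+C_0x^2/2$ convex.
Let $\mu_V$ minimise $\int V\,d\mu-\frac12\iint\log|x-x'|\,d\mu\,d\mu$ among
probability measures on $J$. Suppose that its support $\Sigma$ is a finite union
of intervals, and that $d\mu_V/dx>0$ a.e.\ on $\Sigma$. Suppose also that the
effective potential $V(x)-\int\log|x-x'|\,d\mu_V(x')$ is strictly larger on
$J\setminus\Sigma$ than its equilibrium value $\ell$. Let $r_n$ be measurable
functions bounded above and below by positive constants independent of $n$. Then
the ensembles of order $n$ with weights $r_ne^{-nV}dx$ on $J$ obey the theta law
of $\Sigma$.
\end{corollary}

\begin{proof}
For $r_n=1$, the empirical measure lies in any given neighbourhood of $\mu_V$
except with probability $O(e^{-cn^2})$, for some $c>0$; see for
example~\cite{BG}. The factors $r_n$ change probabilities by at most $e^{O(n)}$,
so the same holds in general.

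Condition on $n-1$ of the unordered eigenvalues, and suppose that their
empirical measure is close to $\mu_V$. The last one has density proportional to
$r_n(x)e^{-nV(x)}\prod_i|x-\lambda_i|$. By upper semicontinuity of the
logarithmic potential, the integral of this function outside a neighbourhood of
$\Sigma$ is at most $e^{-n(\ell+c')}$, for some $c'>0$. By Jensen's inequality on
$\Sigma$, its total integral is at least $e^{-n(\ell+c'/2)}$. A union bound shows
that the spectrum approaches $\Sigma$. Theorem~\ref{thm:criterion}, applied to
compact intervals in the interior of $\Sigma$, gives $E=\Sigma$.
Theorem~\ref{thm:theta} completes the proof.
\end{proof}

\appendix

\section{An integral along a geodesic}\label{app}

We prove~\eqref{key}. Put $\lambda=\log|a/b|$, and assume first that
$|a|\ne|b|$. Direct integration gives
\[
\int_0^\infty|G_{iy}(a,b)|^2\,y\,dy
=\int_0^\infty\frac{(a-b)^2\,y\,dy}{(y^2+a^2)(y^2+b^2)}=\lambda\,\frac{a-b}{a+b}.
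\]
For the second integral we use $y\,dy=-z\,dz$ on $z=iy$, together with
\[
z\,G_z(a,b)^2=\frac a{(z-a)^2}+\frac b{(z-b)^2}
-\frac{a+b}{a-b}\Big(\frac1{z-a}-\frac1{z-b}\Big).
\]
This gives
\[
\re\int_0^\infty G_{iy}(a,b)^2\,y\,dy=2-\lambda\,\frac{a+b}{a-b}.
\]
By symmetry we may take $\lambda>0$. If $ab>0$, then
$(a-b)/(a+b)=\tanh(\lambda/2)$, and the left hand side of~\eqref{key} equals
\[
\lambda\tanh\frac\lambda2+6-3\lambda\coth\frac\lambda2
=\frac2{\sinh\lambda}\big(3\sinh\lambda-\lambda(2+\cosh\lambda)\big).
\]
This is non-positive by the Cusa--Huygens inequality, which follows by comparing
Taylor coefficients. If $ab<0$, then $(a-b)/(a+b)=\coth(\lambda/2)$, and the left
hand side equals
\[
\lambda\coth\frac\lambda2+6-3\lambda\tanh\frac\lambda2\le6+\frac{2\lambda}{\sinh\lambda}\le8 .
\]
The case $a=-b$ follows by continuity.

\end{document}
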